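\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title[A double limit theorem for uniform foliations]
{Universal circles\\ and a double limit theorem\\ for uniform foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\HB}{\overline{\mathbb{H}}{}^3}
\newcommand{\CC}{\widehat{\mathbb{C}}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Su}{S^1_{\mathrm{univ}}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{C})}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Dir}{\operatorname{Dir}}

\begin{document}

\begin{abstract}
Let $\F$ be a transversely oriented uniform taut foliation of a closed
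oriented hyperbolic $3$-manifold $M$. Any two leaves in the universal cover
can be conformally welded along the universal circle. We show that, as the
leaves go to opposite ends of the leaf space, the welded sphere converges to
the sphere at infinity of $M$ with its conformal structure, and the welding
curve converges uniformly to the Cannon--Thurston map. For a slithering over
the circle, it follows that the associated quasi-Fuchsian foliations converge
to the hyperbolic structure of $M$. This extends the double limit theorem for
surface bundles to foliations without compact leaves, and establishes a
convergence predicted by Thurston.
\end{abstract}
\maketitle

\section{Introduction}

In this article $M=\HH/\Gamma$ is a closed oriented hyperbolic $3$-manifold
and $\F$ is a transversely oriented taut foliation of $M$ with smooth leaves.
We write $\widetilde\F$ for its lift to $\HH$ and $L$ for the leaf space of
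$\widetilde\F$. We always assume that $\F$ is {\it uniform}, that is, any two
leaves of $\widetilde\F$ are at finite Hausdorff distance. Then $L$ is a line
\cite[Theorem 1.1]{fp}. Fibrations over the circle are uniform, and so are the
foliations of Thurston's slitherings over the circle \cite{thu}, which exist
on many non-Haken manifolds. A {\it leafwise hyperbolic metric} is a metric of
curvature $-1$ on the leaves which is continuous on $M$ together with its
leafwise derivatives. Such metrics exist by Candel \cite{can}. We fix any two
of them, $g^-$ and $g^+$, possibly equal.

The group $\Gamma$ acts on $L$ and on the universal circle $\Su$. Comparing
these two actions gives much topological information about taut foliations
(see e.g.\ \cite{cd03}, \cite{kano}). Thurston introduced the universal circle
with a further aim, which was to obtain the hyperbolic structure of $M$ from
the foliation by a limiting process. The purpose of this article is to prove
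that this can be done for every uniform foliation.

For a uniform foliation, $\Su$ is canonically the circle at infinity of every
leaf of $\widetilde\F$. The inclusions of the leaves in $\HH$ extend
continuously by a single equivariant surjection
$\kappa:\Su\to\CC=\partial\HH$, the {\it Cannon--Thurston map}
(\cite{ct}, \cite{thu}). For leaves $\lambda<\mu$, consider the sphere
\[
\Sigma(\lambda,\mu)=\lambda\cup\Su\cup\mu .
\]
It has a unique conformal structure extending those of $(\lambda,g^-)$ and
$(\mu,g^+)$. Choose three points of $\Su$ with distinct images under $\kappa$,
and take these images to be $0,1,\infty$. Let
\[
\Psi_{\lambda,\mu}:\Sigma(\lambda,\mu)\to\CC
\]
be the conformal isomorphism sending the three points to $0,1,\infty$. Its
restriction $f_{\lambda,\mu}$ to $\Su$ parametrizes a quasicircle. Apart from
the choice of the three points, these maps are defined without using the
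hyperbolic metric of $M$. Finally, let
$\iota:\Sigma(\lambda,\mu)\to\HB=\HH\cup\CC$ be the inclusion on the two
leaves and $\kappa$ on $\Su$. Our main result is as follows.

\vspace{9pt}
\noindent{\bf Theorem 5.3.}\ {\it
As $\lambda\to-\infty$ and $\mu\to+\infty$ in $L$, the maps
$\iota\circ\Psi_{\lambda,\mu}^{-1}:\CC\to\HB$ converge uniformly to the
identity of $\CC$. In particular, $f_{\lambda,\mu}$ converges uniformly
to $\kappa$.}
\vspace{9pt}

No relation is required between the speeds of $\lambda$ and $\mu$. If $\F$ is
a fibration, $f_{\lambda,\mu}$ parametrizes the limit set of a quasi-Fuchsian
group. The result is then essentially known, by Thurston's double limit
theorem \cite{thu2}, McMullen's convergence theorem \cite{mcm}, and the
convergence of Cannon--Thurston maps (see \cite{ms}). Those arguments rely on
a surface group acting cocompactly on both leaves. For a general uniform
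foliation the stabilizers of $\lambda$ and $\mu$ can be trivial.

Now suppose that $\F$ comes from a slithering. This means that there is a
homeomorphism $Z$ of $L$ commuting with $\Gamma$ such that $Z(\nu)>\nu$ for
all $\nu$. Attaching to each leaf $\nu$ the hyperbolic $3$-space bounded by
$\Sigma(Z^{-n}\nu,Z^n\nu)$, we get a {\it quasi-Fuchsian foliation} with
three-dimensional leaves. It is described by a cocycle
$\rho_n:\Gamma\times L\to\PSL$ (see \S 6).

\vspace{9pt}
\noindent{\bf Theorem 6.1.}\ {\it
For every $\alpha\in\Gamma\subset\PSL$, we have $\rho_n(\alpha,\nu)\to\alpha$
as $n\to\infty$, locally uniformly in $\nu\in L$.}
\vspace{9pt}

In the section ``Preview and Questions'' of \cite{thu}, Thurston predicted
that some relaxation process on quasi-Fuchsian foliations converges to a
foliation with all leaves isometric, and so yields the geometry of $M$.
Theorem 6.1 says that, for hyperbolic $M$, iteration of $Z$ is such a process,
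whatever the initial metrics $g^\pm$. Calegari \cite[\S 5.4]{c00} outlined a
strategy of this kind for all foliations without branching, and attributed the
uniform case to Thurston. To our knowledge no proof of convergence has
appeared outside the fibered case.

We note two limitations. First, our proof uses the hyperbolic structure of
$M$, whose existence is now known from geometrization. We prove that the
process converges and identify its limit, but we do not give a new proof of
hyperbolization. Second, we do not treat the non-uniform foliations included
in Calegari's outline.

The plan is the following. Section 2 collects facts about the universal
circle and the spheres $\Sigma(\lambda,\mu)$. In Section 3 we prove an
estimate for harmonic functions on these spheres, with a constant independent
of $\lambda$ and $\mu$. In Section 4 we deduce that the maps in Theorem 5.3
subconverge to quasiconformal homeomorphisms. In Section 5 we use the order on
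$L$ to show that every limit is conformal. Section 6 treats slitherings.

\section{Universal circle and welding}

The material of this section is essentially known. We include proofs because
we need uniform constants. The distance in $\HH$ is denoted by $d$, and the
Poincar\'e disc by $\DD$. The word {\it leafwise} refers to $g^-$ or $g^+$.

By Calegari \cite{c00} and Fenley \cite{f02}, $\F$ has a regulating transverse
flow. We use only the following property of its lift $\varphi^t$. It is a
continuous flow on $\HH$ commuting with $\Gamma$, and each flow line projects
to $L$ by an increasing homeomorphism. For $\nu\in L$, let $P_\nu:\HH\to\nu$
be the projection along flow lines.

Since $L$ is Hausdorff, the pairs of points lying on a common leaf form a
closed subset of $\HH\times\HH$. The leafwise distance is continuous on this
set, because compact discs in leaves have product neighbourhoods. By
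cocompactness, points of a leaf at bounded distance in $\HH$ are at uniformly
bounded leafwise distance. The converse is clear.

We regard a function on $L$ also as a function on $\HH$.

\begin{lem}\label{height}
There are a nondecreasing function $h:L\to\mathbb{Z}$ and a constant $A$ such
that
\begin{enumerate}
\item[1.] $|h(x)-h(y)|\le d(x,y)+2$ for all $x,y\in\HH$,
\item[2.] $t\le A\,(h(\varphi^tx)-h(x)+1)$ for all $x\in\HH$ and $t\ge0$, and
\item[3.] if $\alpha\in\Gamma$ fixes some leaf, then
$|h(\alpha\nu)-h(\nu)|\le2$ for all $\nu\in L$.
\end{enumerate}
\end{lem}
\begin{proof}
Call two leaves adjacent if they contain points at distance less than $1$, and
let $\delta$ be the resulting graph metric on $L$. It is $\Gamma$-invariant,
and the leaves through $x$ and $y$ are at $\delta$-distance at most
$d(x,y)+1$. Since leaves separate $\HH$, a leaf between two adjacent leaves is
adjacent to both. Hence
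$\delta(\lambda,\nu)+\delta(\nu,\mu)\le\delta(\lambda,\mu)+1$ for
$\lambda\le\nu\le\mu$. Fix $\nu_0$ and put $h(\nu)=\pm\delta(\nu_0,\nu)$, with
the positive sign when $\nu\ge\nu_0$. Then $h$ is nondecreasing and
\[
|h(\mu)-h(\lambda)-\delta(\lambda,\mu)|\le1\qquad(\lambda\le\mu).
\]
This gives 1 and 3.

For 2, it is enough to bound the flow time between adjacent leaves. By
cocompactness, every adjacent pair has a translate in a fixed interval
$[\nu_1,\nu_2]$. By uniformity, $\nu_1$ lies in the $R$-neighbourhood of
$\nu_2$ for some $R$. The flow time from $x$ to the leaf through $y$ is a
continuous $\Gamma$-invariant function of $(x,y)$, so it is bounded on
$\{d(x,y)\le R\}$. Thus every flow line passes from $\nu_1$ to $\nu_2$ in
bounded time.
\end{proof}

By the lemma, $h$ is unbounded in both directions and the flow lines are
uniform quasigeodesics. Also, $d(x,P_\nu x)$ is bounded in terms of
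$|h(x)-h(\nu)|$. It follows that $P_{\nu'}:\nu\to\nu'$ is a leafwise
quasi-isometry, with constants depending only on $|h(\nu)-h(\nu')|$. These
maps identify the circles at infinity of all the leaves, compatibly and
equivariantly. The resulting circle is $\Su$.

By {\it coordinates} we mean an isometric identification of $\HH$ with the
upper half-space $\mathbb{C}\times(0,\infty)$. Given coordinates, let
$B(z,r)\subset\mathbb{C}\times[0,\infty)$ be the closed Euclidean half-ball
with centre $(z,0)$ and radius $r$.

\begin{lem}\label{lines}
\begin{enumerate}
\item[1.] For every $\epsilon>0$ there is $R$ such that, for any $o\in\HH$, a
flow segment missing the $R$-ball about $o$ has Euclidean diameter less than
$\epsilon$ in the ball model centred at $o$.
\item[2.] There is $C_0$ such that, in any coordinates, every point $(z,r)$ is
within distance $C_0$ of a flow line contained in $B(z,r/10)$.
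\end{enumerate}
\end{lem}
\begin{proof}
Statement 1 follows from the Morse lemma. For 2, we may assume $(z,r)=(0,1)$.
Take any flow line, and an element of $\Gamma$ whose attracting fixed point
lies in $\{|w|<1/10\}$ and whose repelling fixed point is not an endpoint of
the line. A high power of this element carries the closure of the line into
the open half-ball of radius $1/10$. The image line works for all nearby
choices of coordinates, and the set of choices is compact modulo $\Gamma$.
\end{proof}

The next proposition is a uniform version of Thurston's result \cite{thu}.
The proof is Mitra's ladder argument \cite{mit}.

\begin{prop}\label{ctmap}
Consider the isometries $u$ from $\DD$ onto leaves of $\widetilde\F$, each
regarded as a map to the ball model centred at $u(0)$. These maps have a
common modulus of continuity for the Euclidean metrics. Their extensions to
the boundary define a continuous equivariant surjection $\kappa:\Su\to\CC$.
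\end{prop}
\begin{proof}
Let $x,a,b$ lie on a leaf $\nu$, and let $\sigma$ be the leafwise geodesic
from $a$ to $b$. We claim that if the geodesic $[a,b]$ of $\HH$ passes within
$R$ of $x$, then $\sigma$ passes within a distance of $x$ depending only
on $R$.

For each value $k$ of $h$ choose a leaf $\nu_k$ with $h(\nu_k)=k$, with $\nu$
among the chosen leaves. Let $\sigma_k$ be the leafwise geodesic from
$P_{\nu_k}a$ to $P_{\nu_k}b$. For $y\in\HH$ with $h(y)=k$, let $\Pi(y)$ be the
point of $\sigma_k$ leafwise nearest to $P_{\nu_k}y$. In the hyperbolic plane,
nearest point projections to geodesic segments are $1$-Lipschitz and commute
with quasi-isometries up to bounded error. So $\Pi$ is a coarsely Lipschitz
retraction onto $\bigcup\sigma_k$ with uniform constants, and this union is
uniformly quasiconvex in $\HH$. Hence some $\sigma_k$ contains a point $y$
with $d(x,y)$ bounded in terms of $R$. Then $|k-h(\nu)|$ is bounded as well.
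Therefore $P_\nu y$ is boundedly close to $x$ and, by the Morse lemma, to
$\sigma$. This proves the claim.

If two points of $\DD$ are close in the Euclidean metric, then either they are
hyperbolically close or the geodesic between them is far from $0$. So the
claim gives the modulus of continuity. The boundary map does not depend on the
leaf, since $P_{\nu'}|_\nu$ moves points a bounded distance. Its image is
closed, nonempty and $\Gamma$-invariant, hence equal to $\CC$.
\end{proof}

We use the standard theory of quasiconformal maps \cite{lv}, \cite{aim}. A
homeomorphism of $\CC$ is {\it normalized} if it fixes $0,1,\infty$. To
normalize a homeomorphism is to postcompose it with a M\"obius map so that
this holds. Recall that normalized $K$-quasiconformal maps form a compact
family, and that quasicircles have measure zero and are removable. We also use
the Douady--Earle extension \cite{de} of circle homeomorphisms to
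homeomorphisms of $\overline\DD$. It is conformally natural and smooth in
$\DD$. It depends continuously on the boundary map, both uniformly on
$\overline\DD$ and in the $C^\infty$ topology on $\DD$. It is quasiconformal,
with controlled constant, if the boundary map is quasisymmetric. We write
\[
e_{\nu,\nu'}:\nu\to\nu'
\]
for the Douady--Earle extension of the identity of $\Su$. Its dilatation is
bounded in terms of $|h(\nu)-h(\nu')|$.

For $\lambda<\mu$, the {\it slab} $X=X(\lambda,\mu)\subset\HH$ is the union of
the leaves in $[\lambda,\mu]$. The flow identifies $X$ with
$\mu\times[\lambda,\mu]$. Let $\overline X=X\cup\Su$ be obtained from
$(\mu\cup\Su)\times[\lambda,\mu]$ by collapsing each segment
$\{p\}\times[\lambda,\mu]$, $p\in\Su$, to a point. It is a closed $3$-ball
with boundary $\Sigma=\Sigma(\lambda,\mu)$. The inclusion of $X$ and the map
$\kappa$ define a continuous map $\iota:\overline X\to\HB$. We orient $\Sigma$
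and $\CC$ as the boundaries of $\overline X$ and $\HB$.

From now on the lower leaf of a slab carries $g^-$ and the upper leaf carries
$g^+$. Let $u:\DD\to\mu$ be an orientation preserving isometry. Define a
homeomorphism $\omega:\CC\to\Sigma$ by $\omega=u$ on $\overline\DD$ and
$\omega(z)=e_{\mu,\lambda}(u(1/\bar z))$ outside $\DD$. Solving the Beltrami
equation for the structure pulled back by $\omega$, we obtain a conformal
structure on $\Sigma$ which extends those of $\lambda$ and $\mu$, and in which
$\Su$ is a quasicircle. It is unique by removability.

\begin{lem}\label{fixedslab}
Fix a slab $X$. For each $y\in X$ there is a conformal isomorphism
$G_y:\CC\to\Sigma$ such that the maps $\iota\circ G_y$, each regarded as a map
to the ball model centred at $y$, have a common modulus of continuity. This
modulus may depend on $X$.
\end{lem}
\begin{proof}
The points $P_\mu y$ and $P_\lambda y$ are at bounded distance from $y$. Take
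$u$ as above with $u(0)=P_\mu y$, and an isometry $u':\DD\to\lambda$ with
$u'(0)=P_\lambda y$. The maps $u'^{-1}P_\lambda u$ are uniform
quasi-isometries of $\DD$ fixing $0$. So their boundary maps, and hence the
maps $u'^{-1}e_{\mu,\lambda}u$, lie in a compact family of homeomorphisms. By
Proposition \ref{ctmap}, the maps $\iota\circ\omega$ are equicontinuous. The
maps $\omega$ are $K$-quasiconformal with $K=K(X)$. Precomposing each with a
suitable normalized $K$-quasiconformal map gives $G_y$.
\end{proof}

\section{An estimate independent of the slab}

Let $X=X(\lambda,\mu)$ be a slab. Define the {\it depth} of $x\in\HH$ by
\[
\dep(x)=\min\{h(\mu)-h(x),\ h(x)-h(\lambda)\}.
\]
Points of positive depth lie in the interior of $X$, points of
$\lambda\cup\mu$ have depth $0$, and
\begin{equation}\label{lip}
|\dep(x)-\dep(y)|\le d(x,y)+2 .
\end{equation}
Given coordinates, we put
\[
E(z,r)=\{a\in\Sigma\mid\iota(a)\in B(z,r)\}.
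\]
We first show that, seen from a deep point, $\iota|_\Sigma$ has some of the
topological properties of a homeomorphism onto $\CC$. Let $T$ be the solid
torus $\{(w,s)\mid 7/4\le|w|\le13/4,\ 0\le s\le1/4\}$.

\begin{lem}\label{top}
There is $D_0$ such that the following hold for every slab and all coordinates
with $\dep(0,1)\ge D_0$.
\begin{enumerate}
\item[1.] Any two points of $E(0,1)$ are joined by a path in $E(0,2)$.
\item[2.] Let $c$ be a loop in $\Sigma$ such that $\iota\circ c$ lies in $T$
and generates $\pi_1(T)$. Then no component of $\Sigma-c$ meets both $E(0,1)$
and $\Sigma-E(0,4)$.
\end{enumerate}
\end{lem}
\begin{proof}
We measure closeness in the ball model centred at $(0,1)$, and fix a small
$\epsilon>0$. By Lemma \ref{lines}, if $D_0$ is large then the retraction
$\HH\to X$ along flow lines moves every point by less than $\epsilon$.

This allows us to lift paths and discs approximately. Suppose that $f$ is a
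map from an interval or a disc to $\HB$, and that a lift of its boundary
values through $\iota$ is given. Then the lift extends to a map $\tilde f$
into $\overline X$ such that $\iota\circ\tilde f$ is $3\epsilon$-close to $f$.
Indeed, on a thin collar we push the given lift into $X$ by a very short
homotopy in $\overline X$. On the remaining part we perturb $f$ to a map into
$\HH$ with the new boundary values, and compose with the retraction.

We also use the following fact about the ball $\overline X$. Let $\gamma$ be a
path with endpoints $a,b\in\Sigma$, let $\Delta$ be a singular disc with
boundary $c\subset\Sigma$, and suppose they meet only in the interior of
$\overline X$. Then their algebraic intersection number is, up to sign, the
class of $c$ in $H_1(\Sigma-\{a,b\})$.

To prove 1, take a compact subsurface $S\subset E(0,2)$ containing $E(0,3/2)$
in its interior. Suppose that $a,b\in E(0,1)$ lie in different components of
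$S$. Then some boundary circle $c$ of $S$ separates them. Join $\iota(a)$ to
$\iota(b)$ in $B(0,1)$, and fill $\iota\circ c$ by a disc in $\HB-B(0,3/2)$.
For small $\epsilon$ the approximate lifts of the path and the disc are
disjoint, a contradiction.

To prove 2, let $a\in E(0,1)$ and $b\notin E(0,4)$. Join $\iota(a)$ to $(0,1)$
in $B(0,1)$, go up the vertical axis to $(0,4)$, and continue to $\iota(b)$
outside $B(0,4)$. Fill $\iota\circ c$ by raising it vertically to height $2$
and then contracting it radially in that horizontal plane. The path and the
disc lie in two fixed compact sets which meet only at $(0,2)$, and their
intersection number is $\pm1$. Since $\iota$ is a homeomorphism over a fixed
neighbourhood of $(0,2)$, the approximate lifts also have intersection number
$\pm1$ for small $\epsilon$. So $c$ separates $a$ from $b$.
\end{proof}

For a real function $u$ and a set $E\subset\Sigma$, we write $\osc(u;E)$ for
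the oscillation of $u$ on $E$ and $\Dir(u;E)=\int_E|\nabla u|^2$ for its
Dirichlet integral. The next proposition is the main estimate. Its proof is a
length--area argument, in the spirit of the comparisons of discrete and
classical moduli in \cite{cannon} and \cite{bk}. We cover an annulus by small
cells chosen so that almost all of them, by area, correspond to points near
$\lambda$ or $\mu$. On those cells we can work inside a single leaf. The other
cells contribute a small multiple of the constant being estimated.

\begin{prop}\label{key}
There are constants $D_1$ and $W$ with the following property. For every slab
and all coordinates, if $\dep(z,r)\ge D_1$ and $u$ is harmonic on a
neighbourhood of $E(z,4r)$, then
\[
\osc(u;E(z,r))^2\le W\Dir(u;E(z,4r)-E(z,r)).
\]
\end{prop}
\begin{proof}
Let $D\ge D_0+3$ be a large number, to be fixed at the end. We consider slabs
with $h(\mu)-h(\lambda)\ge3D$. The letter $C$ denotes constants independent of
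$X$ and $D$, and $C(D)$ denotes constants independent of $X$. All requirements
that $D$ be large will be independent of $X$.

\medskip\noindent{\it Step 1: a constant depending on $X$.}
Let $W(X)$ be the least constant such that
\[
\osc(u;E(z,r))^2\le W(X)\Dir(u;E(z,4r))
\]
for all coordinates, all $(z,r)$ of depth at least $D$, and all $u$ harmonic
near $E(z,4r)$. We check that $W(X)<\infty$. Give $\Sigma$ the spherical
metric coming from $G_y$ in Lemma \ref{fixedslab}, where $y=(z,r)$. There is
$\eta=\eta(X)>0$ such that the $\eta$-neighbourhood of $E(z,2r)$ lies in
$E(z,4r)$. Cover $\Sigma$ by discs of radius $\eta/4$, their number depending
only on $\eta$. On each disc that meets $E(z,2r)$, the interior gradient
estimate bounds the oscillation of $u$ by $C\Dir(u;E(z,4r))^{1/2}$. Lemma
\ref{top}.1 now shows that $W(X)$ is finite.

From now on we normalize $(z,r)=(0,1)$, call this point $o$, and assume that
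$\dep(o)\ge D$ and that $u$ is harmonic near $E(0,4)$.

\medskip\noindent{\it Step 2: the size of the cells.}
Let $N$ be the set of points $(w,s)\in\HH$ with $|w|\le4$, $s\le1$ and
$\dep(w,s)\le0$. Such a point is within $4+\log(1/s)$ of $o$, so \eqref{lip}
gives
\begin{equation}\label{low}
s\le e^{6-D}\qquad\text{for }(w,s)\in N.
\end{equation}
Let $0<\theta_0<e^{-D}$. Choose finitely many points $(z_k,s_k)\in N$ which
are $\frac1{10}$-dense, for $d$, in $\{(w,s)\in N\mid s\ge\theta_0\}$. Put
\[
\theta(w)=\max\bigl\{\theta_0,\ \max_k\,(s_k-|w-z_k|)\bigr\},\qquad
y(w)=(w,\theta(w)/100).
\]
The function $\theta$ is $1$-Lipschitz and at most $e^{6-D}$. By the density
of the chosen points,
\begin{equation}\label{cone}
(w',s)\in N,\quad s\ge\theta_0,\quad|w-w'|\le s/2
\quad\Longrightarrow\quad\theta(w)\ge s/4 .
\end{equation}
In particular $(w,10\,\theta(w))\notin N$. So \eqref{lip} gives
\begin{equation}\label{notout}
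\dep y(w)\ge-8\qquad(|w|\le4).
\end{equation}

We claim that, if $\theta_0$ is small enough (depending on $X$ and the
coordinates), then
\begin{equation}\label{bad}
\operatorname{area}\{w\mid|w|\le7/2,\ \dep y(w)\ge D-3\}\le Ce^{-D}.
\end{equation}

First consider the points with $\theta(w)=\theta_0$. Let $U$ be the union of
the discs $\{|w-w'|<s/2\}$ over all $(w',s)\in N$. Every point of $\HH$ is
within a distance depending only on $X$ of a point of depth at most $0$. Apply
this to $(w,s)$ with $|w|\le7/2$ and $s\to0$. We find discs in $U$ of radius
comparable to $s$ at distance $O(s)$ from $w$. So $w$ is not a density point
of the complement of $U$, and $U$ has full measure in $\{|w|\le7/2\}$. By
\eqref{cone}, the set $\{\theta=\theta_0\}$ misses all the discs with
$s>4\theta_0$. Hence its area within $\{|w|\le7/2\}$ is less than $e^{-D}$ for
small $\theta_0$.

Every other point lies in one of the disjoint sets
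\[
V_k=\{w\mid|w-z_k|\le s_k,\ k\text{ is the least index maximizing }
s_k-|w-z_k|\},
\]
and satisfies $\theta(w)=s_k-|w-z_k|$. For such a point,
\[
d(y(w),(z_k,s_k))\le1+\log(100\,s_k/\theta(w)).
\]
If $\dep y(w)\ge D-3$, then \eqref{lip} gives $\theta(w)\le\epsilon s_k$ with
$\epsilon=100\,e^{6-D}$. That is, $|w-z_k|\ge(1-\epsilon)s_k$. By the triangle
inequality, $V_k$ is empty or star-shaped about $z_k$. So the part of $V_k$
where $|w-z_k|\ge(1-\epsilon)s_k$ has area at most
$2\epsilon\operatorname{area}(V_k)$. The sets $V_k$ lie in $\{|w|\le5\}$, and
summing over $k$ proves \eqref{bad}. We fix such a $\theta_0$.

\medskip\noindent{\it Step 3: the cells.}
Choose a maximal family of points $w_i$ in the annulus $\{2\le|w|\le3\}$ such
that the discs of radius $r_i/25$ about them are disjoint, where
$r_i=\theta(w_i)/100$. The family is finite. Put $y_i=y(w_i)=(w_i,r_i)$. Since
$\theta$ is $1$-Lipschitz, the discs $\Delta_i=\{|w-w_i|<r_i/10\}$ cover the
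annulus, and the half-balls $B(w_i,4r_i)$ overlap with multiplicity at most
$C$. The points $y_i$ are uniformly separated in $\HH$.

Call $i$ {\it deep} if $\dep(y_i)\ge D$, and {\it shallow} otherwise. For deep
$i$, the disc of radius $r_i/25$ about $w_i$ lies in the set in \eqref{bad}.
Therefore
\begin{equation}\label{sums}
\sum_i r_i^2\le C,\qquad\sum_{i\ \mathrm{deep}}r_i^2\le Ce^{-D}.
\end{equation}

By Lemma \ref{lines}, there is a point $x_i$ within $C_0$ of $y_i$ whose flow
line lies in $B(w_i,r_i/10)$. Let $\nu_i=\mu$ if
$h(\mu)-h(y_i)\le h(y_i)-h(\lambda)$, and $\nu_i=\lambda$ otherwise. Put
\[
a_i=P_{\nu_i}x_i\in E(w_i,r_i/10).
\]
Say that $j$ is a {\it neighbour} of $i$ if $\Delta_i$ meets $\Delta_j$. In
that case $d(y_i,y_j)\le1$ and $a_j\in E(w_i,r_i/2)$. We shall construct paths
$c_{ij}$ from $a_i$ to $a_j$ in $E(w_i,1/10)$, and estimate
\[
m_i=\max_j\ \max_{c_{ij}}\,|u-u(a_i)|.
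\]

Let $i$ be deep. Then $\dep(w_i,r_i/2)\ge D_0$, so Lemma \ref{top}.1 provides
a path $c_{ij}$ in $E(w_i,r_i)$. Hence $m_i^2\le W(X)\Dir(u;E(w_i,4r_i))$.
Writing $\mathcal{E}=\Dir(u;E(0,4)-E(0,1))$, we obtain
\begin{equation}\label{deepsum}
\sum_{i\ \mathrm{deep}}m_i^2\le C\,W(X)\,\mathcal{E}.
\end{equation}

\medskip\noindent{\it Step 4: the shallow cells.}
Let $i$ be shallow, and assume by symmetry that $\nu_i=\mu$. By
\eqref{notout}, we have $-8\le h(\mu)-h(y_i)<D$. Since
$h(\mu)-h(\lambda)\ge3D$, every neighbour $j$ also has $\nu_j=\mu$. Let
$c_{ij}$ be the image under $P_\mu$ of the geodesic $[x_i,x_j]$ of $\HH$.

A point $x\in[x_i,x_j]$ is within $C_0+1$ of $y_i$. So
\[
|h(\mu)-h(x)|\le D+C,\qquad x\in B(w_i,Ce^{-D}),\qquad d(x,o)\ge D-C .
\]
By Lemma \ref{lines}, there is a constant $R$ such that a flow segment which
starts in $B(0,4)$ and misses the $R$-ball about $o$ has Euclidean diameter
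less than $1/20$ in our coordinates. Suppose that the flow segment from $x$ to
$\mu$ contains a point $x'$ of this ball. Then $h(\mu)-h(x')\ge D-R-2>0$. So
the segment runs forward from $x$ through $x'$, and $h(x')-h(x)\le C+R+2$. By
Lemma \ref{height}, $d(x,x')$ is bounded independently of $D$. For large $D$
this contradicts $d(x,o)\ge D-C$. Thus the segment misses the ball, and
$c_{ij}\subset E(w_i,1/10)$.

Let $U_i\subset\mu$ be the leafwise $1$-neighbourhood of $\bigcup_jc_{ij}$.
The points of $c_{ij}$ belong to $N$, so \eqref{low} shows that
$U_i\subset E(w_i,1/5)$ for large $D$. Hence $U_i\subset E(0,4)-E(0,1)$.
Moreover, $U_i$ lies within distance $C(D)$ of $y_i$ in $\HH$. It follows that
the leafwise diameter of $U_i$ is at most $C(D)$, and that the sets $U_i$
overlap with multiplicity at most $C(D)$. Cover the connected set
$\bigcup_jc_{ij}$ by $C(D)$ leafwise discs of radius $1/2$ centred on it. The
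interior gradient estimate in the hyperbolic plane $\mu$ then gives
$m_i^2\le C(D)\Dir(u;U_i)$. Therefore
\begin{equation}\label{shallowsum}
\sum_{i\ \mathrm{shallow}}m_i^2\le C(D)\,\mathcal{E}.
\end{equation}

\medskip\noindent{\it Step 5: conclusion.}
For $2\le t\le3$, let $I(t)$ be the set of $i$ such that $\Delta_i$ meets the
circle $\{|w|=t\}$. Divide this circle into arcs, each contained in some
$\Delta_i$. The indices of consecutive arcs are neighbours, so the
corresponding paths $c_{ij}$ form a loop $c$ in $\Sigma$. Straight line
homotopies in the convex sets $B(w_i,1/10)\subset T$ deform $\iota\circ c$ to
the circle. By Lemma \ref{top}.2 and the maximum principle,
\[
\osc(u;E(0,1))\le\osc(u;c)\le2\sum_{i\in I(t)}m_i .
\]
Integrating over $t$ gives $\osc(u;E(0,1))\le\sum_ir_im_i$. We apply the
Cauchy--Schwarz inequality to the deep and the shallow indices separately. By
\eqref{sums}, \eqref{deepsum} and \eqref{shallowsum},
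\begin{equation}\label{final}
\osc(u;E(0,1))^2\le\bigl(Ce^{-D}W(X)+C(D)\bigr)\,\mathcal{E}.
\end{equation}

Now fix $D$ so large that $Ce^{-D}\le1/2$. Then \eqref{final} implies
$W(X)\le W(X)/2+C(D)$. Since $W(X)$ is finite, $W(X)\le2C(D)$. Substituting
this in \eqref{final} gives the required inequality with $W=2C(D)$. We take
$D_1=2D$, so that any slab containing a point of depth at least $D_1$
satisfies $h(\mu)-h(\lambda)\ge3D$.
\end{proof}

\section{Limits of welded spheres}

A sequence of slabs $X_n=X(\lambda_n,\mu_n)$ is {\it exhausting} if
$\lambda_n\to-\infty$ and $\mu_n\to+\infty$. Then the depth of every point of
$\HH$ tends to infinity. We write $\Sigma_n$, $\Psi_n$ and $f_n$ for the
objects associated with $X_n$ in the introduction.

\begin{prop}\label{sub}
Every exhausting sequence has a subsequence along which
$\iota\circ\Psi_n^{-1}$ converges uniformly to $\Phi^{-1}$, for some
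normalized orientation preserving homeomorphism $\Phi$ of $\CC$. Along this
subsequence $f_n\to\Phi\circ\kappa$ uniformly.
\end{prop}
\begin{proof}
Identify $\Sigma_n$ with $\CC$ by $\Psi_n$. Pass to a subsequence so that the
sets $\{(\iota(a),a)\mid a\in\Sigma_n\}$ converge in the Hausdorff topology.
The limit $\Lambda$ is a compact subset of $\CC\times\CC$. It projects onto
both factors and contains $(0,0)$, $(1,1)$ and $(\infty,\infty)$.

Let $q$ be the chordal metric. We claim that for every $\epsilon>0$ there is
$k$ with the following property. Suppose that $(\xi_i,a_i)\in\Lambda$ for
$1\le i\le4$, and that in some coordinates $|\xi_1|,|\xi_2|<1$ and
$|\xi_3|,|\xi_4|>4^{k+1}$. Then
\begin{equation}\label{cross}
q(a_1,a_2)\,q(a_3,a_4)\le\epsilon\,q(a_1,a_3)\,q(a_2,a_4).
\end{equation}

It suffices to prove \eqref{cross}, for large $n$, for points $a_1,a_2$ in
$E(0,1)\subset\Sigma_n$ and distinct points $a_3,a_4$ outside $E(0,4^{k+1})$.
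Apply Lemma \ref{top}.1 at $(0,4^{k+1})$, with the roles of $0$ and $\infty$
exchanged. It gives an arc $J$ from $a_3$ to $a_4$ which misses $E(0,4^k)$.
Let $\psi:\Sigma_n-J\to\DD$ be a Riemann map with $\psi(a_1)=0$ and
$\psi(a_2)=t\ge0$. The function $\operatorname{Re}\psi$ has Dirichlet integral
$\pi$. Apply Proposition \ref{key} at $(0,4^j)$ for $0\le j<k$ and add the
inequalities. We get $kt^2\le\pi W$. Now send $a_4$ to infinity by a M\"obius
map. Koebe's growth theorem and one-quarter theorem for $\psi^{-1}$ give
\[
\frac{|a_1-a_2|}{|a_1-a_3|}\le\frac{4t}{(1-t)^2}.
\]
The right side is at most $\epsilon$ if $k$ is large. This proves the claim.

Suppose that $(\xi,a_1)$ and $(\xi,a_2)$ lie in $\Lambda$. Take $\xi_3=a_3$
and $\xi_4=a_4$ to be two of $0,1,\infty$ different from $\xi$. Then
\eqref{cross} holds for every $\epsilon$, so $a_1=a_2$. Thus $\Lambda$ is the
graph of a continuous surjection $\Phi$.

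Suppose next that $\Phi(\xi_1)=\Phi(\xi_3)$ with $\xi_1\ne\xi_3$. Choose
$\xi_4$ with a different image. By \eqref{cross}, $\Phi(\xi_2)=\Phi(\xi_1)$
for all $\xi_2$ near $\xi_1$. So a fibre of $\Phi$ with more than one point is
open and closed, which is impossible. Hence $\Phi$ is a homeomorphism.

Convergence of the graphs now means that $\iota\circ\Psi_n^{-1}\to\Phi^{-1}$
uniformly. The map $\iota|_{\Sigma_n}$ has degree one about any interior point
of $X_n$, so $\Phi$ preserves orientation. The last assertion follows from
$\iota\circ\Psi_n^{-1}\circ f_n=\kappa$.
\end{proof}

Let $\mathcal{C}$ be the set of homeomorphisms $\Phi$ of $\CC$ such that
$\Phi^{-1}$ is the uniform limit of $\iota\circ G_n$, for some exhausting
sequence and some conformal isomorphisms $G_n:\CC\to\Sigma_n$. An element
$\alpha\in\Gamma$ maps $\Sigma(\lambda,\mu)$ conformally onto
$\Sigma(\alpha\lambda,\alpha\mu)$ and commutes with $\iota$. Hence
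$\mathcal{C}$ is invariant under $\Phi\mapsto m\circ\Phi\circ\alpha^{-1}$ for
$m\in\PSL$, and the new element is obtained from the slabs $\alpha X_n$. Let
$\mathcal{C}_0$ be the set of normalized elements of $\mathcal{C}$. For
$\Phi\in\mathcal{C}_0$ the M\"obius maps $\Psi_n\circ G_n$ tend to the
identity, so we may take $G_n=\Psi_n^{-1}$.

\begin{prop}\label{qc}
The set $\mathcal{C}_0$ is compact in the group of homeomorphisms of $\CC$,
and its elements are quasiconformal.
\end{prop}
\begin{proof}
Given $\Phi_n\in\mathcal{C}_0$, choose an exhausting sequence such that
$\iota\circ\Psi_n^{-1}$ is within $1/n$ of $\Phi_n^{-1}$. Proposition
\ref{sub} gives a subsequence of $\Phi_n$ converging in $\mathcal{C}_0$.

Let $\Phi\in\mathcal{C}_0$. Since $\Gamma$ is cocompact, it follows that the
normalizations of the maps $\Phi\circ m$, $m\in\PSL$, lie in a compact set of
homeomorphisms. Taking $m$ affine, we see that
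$|\Phi(\xi'')-\Phi(\xi)|/|\Phi(\xi')-\Phi(\xi)|$ is bounded over all triples
with $|\xi''-\xi|=|\xi'-\xi|>0$. So $\Phi$ is quasiconformal.
\end{proof}

\section{Conformality of the limit}

For a fibration, every $\Phi\in\mathcal{C}$ conjugates the fibre group to a
Kleinian group, and a rigidity theorem shows that $\Phi$ is conformal. In
general we do not know beforehand that $\Phi$ conjugates any nontrivial
element of $\Gamma$ to a M\"obius map. We use instead a single element fixing
a leaf, and the fact that its powers move every leaf monotonically.

\begin{lem}\label{rot}
Some $\alpha\in\Gamma$ fixes a point of $L$ and is conjugate in $\PSL$ to
$z\mapsto\zeta z$ with $\zeta\notin\mathbb{R}$.
\end{lem}
\begin{proof}
Regard $\PSL$ as a real algebraic group. The imaginary part of
$\operatorname{tr}^2=\zeta+\zeta^{-1}+2$ is a nonzero polynomial on it. So it
suffices to show that the elements of $\Gamma$ fixing a point of $L$ form a
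Zariski dense set. By the Borel density theorem, $\Gamma$ and
$[\Gamma,\Gamma]$ are Zariski dense. So is any semigroup generating $\Gamma$
as a group, because the Zariski closure of a semigroup is a group.

A compact interval of $L$ meets every orbit, so there is a minimal nonempty
closed invariant subset of $L$. If it is discrete, $\Gamma$ acts on it through
a cyclic group, and $[\Gamma,\Gamma]$ fixes it pointwise. Otherwise,
collapsing the closures of the complementary intervals gives a minimal action
on a line $L'$. An element with a fixed point in $L'$ has one in $L$. If every
element acts on $L'$ either freely or trivially, then $[\Gamma,\Gamma]$ acts
trivially on $L'$ by H\"older's theorem, and we are done again.

In the remaining case, the iterates of some element contract a nondegenerate
compact interval $I\subset L'$ to a point. By minimality, $I$ can be mapped
into any open interval. Every element of the semigroup
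$S=\{\gamma\in\Gamma\mid\gamma I\subset I\}$ has a fixed point. If the
interiors of $I$ and $\gamma I$ meet, choose $\beta$ with
$\beta I\subset I\cap\gamma^{-1}I$. Then $\beta$ and $\gamma\beta$ lie in $S$.
Such elements $\gamma$ generate $\Gamma$, since the translates of the interior
of $I$ cover the connected space $L'$. Hence $S$ generates $\Gamma$.
\end{proof}

\begin{lem}\label{var}
For every $\epsilon>0$ there is $k$ with the following property. Let
$\lambda_0,\dots,\lambda_k$ and $\mu_0,\dots,\mu_k$ be monotone sequences in
$L$, each nondecreasing or nonincreasing, such that for all $j$
\[
\lambda_j<\mu_j,\qquad|h(\lambda_j)-h(\lambda_0)|\le2,\qquad
|h(\mu_j)-h(\mu_0)|\le2 .
\]
Then for some $j<k$ the maps $f_{\lambda_j,\mu_j}$ and
$f_{\lambda_{j+1},\mu_{j+1}}$ are uniformly $\epsilon$-close.
\end{lem}
\begin{proof}
The maps $e_{\lambda_0,\lambda_j}$, $e_{\mu_0,\mu_j}$ and the identity of
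$\Su$ form a homeomorphism
$e_j:\Sigma(\lambda_0,\mu_0)\to\Sigma(\lambda_j,\mu_j)$. By removability, it
is $K$-quasiconformal for a constant $K$ independent of all the leaves. The
map
\[
Q_j=\Psi_{\lambda_j,\mu_j}\circ e_j\circ\Psi_{\lambda_0,\mu_0}^{-1}
\]
is normalized and satisfies
$Q_j\circ f_{\lambda_0,\mu_0}=f_{\lambda_j,\mu_j}$. Let $\beta_j$ be its
Beltrami coefficient.

Work with the metric $g^+$. For a leafwise unit vector $v$ at $x\in\HH$ and
for $t\in\mathbb{R}$, let $\nu$ and $\nu'$ be the leaves through $x$ and
$\varphi^tx$. Let $b(v,t)\in\mathbb{C}$ be the value on $v$ of the Beltrami
differential of $e_{\nu,\nu'}$. We check that $b$ is continuous. Let
$(v_n,t_n)\to(v,t)$. Identify the source leaves with $\DD$ by means of the
vectors $v_n$, and the target leaves by means of a convergent sequence of unit
vectors at the flowed base points. The flow projections become uniform
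quasi-isometries of $\DD$ which fix $0$ and converge pointwise. So their
boundary maps converge uniformly, and the derivatives at $0$ of the
Douady--Earle extensions converge. Thus $b$ is continuous. Being
$\Gamma$-invariant, it is uniformly continuous for $|t|\le3A$. The same holds
for $g^-$.

Given $\epsilon'>0$, choose $\eta>0$ such that $|b(v,t)-b(v,t')|<\epsilon'$,
for both metrics, whenever $|t|,|t'|\le3A$ and $|t-t'|<\eta$. For $x\in\mu_0$,
let $t_j$ be the flow time from $x$ to $\mu_j$. The sequence $t_j$ is
monotone, $t_0=0$, and $|t_j|\le3A$ by Lemma \ref{height}. So
$|t_{j+1}-t_j|\ge\eta$ for at most $3A/\eta$ indices $j$. The same applies on
$\lambda_0$. Since a quasicircle has measure zero,
\[
\sum_{j<k}|\beta_{j+1}-\beta_j|\le k\epsilon'+6A/\eta
\]
almost everywhere on $\CC$. If $k\ge6A/(\eta\epsilon')$, then for some $j$ the
spherical mean of $|\beta_{j+1}-\beta_j|$ is at most $2\epsilon'$.

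The spherical Jacobians of normalized $K$-quasiconformal maps are uniformly
integrable, by Bojarski's higher integrability theorem (see \cite{aim}). So
the Beltrami coefficient of $Q_{j+1}\circ Q_j^{-1}$ tends to zero in measure
as $\epsilon'\to0$, uniformly in all the data. A sequence of normalized
$K^2$-quasiconformal maps whose coefficients tend to zero in measure converges
uniformly to the identity. Hence $Q_{j+1}$ is $\epsilon$-close to $Q_j$ when
$\epsilon'$ is small enough in terms of $\epsilon$ and $K$.
\end{proof}

We can now prove the main theorem. The proof begins with the blow-up at a
point of differentiability, familiar from Mostow rigidity (see \cite{tuk}).

\begin{thm}\label{main}
Let $M=\HH/\Gamma$ be a closed oriented hyperbolic $3$-manifold, $\F$ a
transversely oriented uniform taut foliation of $M$, and $g^\pm$ leafwise
hyperbolic metrics. As $\lambda\to-\infty$ and $\mu\to+\infty$ in $L$, the
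maps $\iota\circ\Psi_{\lambda,\mu}^{-1}:\CC\to\HB$ converge uniformly to the
identity of $\CC$. In particular, $f_{\lambda,\mu}$ converges uniformly
to $\kappa$.
\end{thm}
\begin{proof}
By Proposition \ref{sub}, it is enough to show that every element of
$\mathcal{C}$ is a M\"obius map. This statement does not depend on the
normalization. So we may assume that the element of Lemma \ref{rot} is
$\alpha(z)=\zeta z$. For $|c|<1$, put
\[
A_c(z)=\frac{z+c\bar z}{1+c}.
\]

Suppose that $\Phi\in\mathcal{C}_0$ is not conformal. By Proposition \ref{qc},
there is $\xi\in\mathbb{C}$ at which $\Phi$ has an invertible derivative that
is not complex linear. Put $m_n(z)=\xi+z/n$. The normalizations of
$\Phi\circ m_n$ converge uniformly on $\CC$ to $A_{c'}$ for some $c'\ne0$. Let
\[
Y=\{m\in\PSL\mid A_{c'}\circ m\in\mathcal{C}\}.
\]
By cocompactness and after passing to a subsequence, $m_n=\gamma_nm'_n$ with
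$\gamma_n\in\Gamma$ and $m'_n\to m'$. Since $\Phi\circ\gamma_n\in\mathcal{C}$
and $\mathcal{C}_0$ is compact, we have $m'^{-1}\in Y$. Thus $Y$ is nonempty.

The set $Y$ is also closed, and invariant under right multiplication by
$\Gamma$ and under left multiplication by the group
$\{z\mapsto az+b\mid a>0,\ b\in\mathbb{C}\}$. The latter group is cocompact in
$\PSL$. So $\{m^{-1}(\infty)\mid m\in Y\}$ is a nonempty closed
$\Gamma$-invariant subset of $\CC$, hence all of $\CC$. In particular, $Y$
contains an affine map. Therefore $A_c\in\mathcal{C}_0$ for some $c\ne0$.

Let $X(\lambda_n,\mu_n)$ be an exhausting sequence giving $A_c$. The
normalization of $A_c\circ\alpha^{-j}$ is $A_{c_j}$, where
$c_j=c\,(\zeta/\bar\zeta)^j$. So for each $j$,
\[
f_{\alpha^j\lambda_n,\,\alpha^j\mu_n}\longrightarrow A_{c_j}\circ\kappa
\qquad(n\to\infty)
\]
uniformly. As $\zeta$ is not real, $|c_{j+1}-c_j|$ is a positive constant,
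while $|c_j|=|c|$. Since $\kappa$ is onto, there is $\epsilon>0$ such that
$A_{c_j}\circ\kappa$ and $A_{c_{j+1}}\circ\kappa$ are at uniform distance at
least $2\epsilon$ for every $j$.

Take $k$ from Lemma \ref{var} for this $\epsilon$. For each $n$, the sequences
$\alpha^j\lambda_n$ and $\alpha^j\mu_n$ are monotone in $j$, because $\alpha$
preserves the order of $L$. Every $\alpha^j$ fixes a leaf, so Lemma
\ref{height}.3 gives the required bounds on $h$. For large $n$, the conclusion
of Lemma \ref{var} contradicts the preceding paragraph.
\end{proof}

\section{Slitherings and quasi-Fuchsian foliations}

Suppose that $\F$ comes from a slithering with structure map $Z$. For $n\ge1$
and $\nu\in L$, write $\Psi_n^\nu=\Psi_{Z^{-n}\nu,Z^n\nu}$. Since $Z$ commutes
with $\Gamma$, the formula
\[
\rho_n(\alpha,\nu)=\Psi_n^{\alpha\nu}\circ\alpha\circ(\Psi_n^\nu)^{-1}
\]
defines an element of $\PSL$, and
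$\rho_n(\alpha\beta,\nu)=\rho_n(\alpha,\beta\nu)\rho_n(\beta,\nu)$. The
Beltrami coefficients in the proof of Lemma \ref{var} depend continuously on
the target leaves at each point, so $\rho_n$ is continuous in $\nu$. Thus
$\Gamma$ acts on $L\times\HH$ by
\[
\alpha\cdot(\nu,x)=(\alpha\nu,\ \rho_n(\alpha,\nu)\,x),
\]
permuting the leaves $\{\nu\}\times\HH$ isometrically. This is the $n$th
quasi-Fuchsian foliation, described in its universal cover.

\begin{thm}\label{slither}
Let $M$, $\F$ and $g^\pm$ be as in Theorem \ref{main}, and suppose that $\F$
comes from a slithering. For every $\alpha\in\Gamma\subset\PSL$, we have
$\rho_n(\alpha,\nu)\to\alpha$ as $n\to\infty$, locally uniformly
in $\nu\in L$.
\end{thm}
\begin{proof}
Let $\nu_n$ be a bounded sequence in $L$. Then $Z^{\pm n}\alpha\nu_n$ tends to
$\pm\infty$. If $p\in\Su$ is one of the three normalizing points, Theorem
\ref{main} gives
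\[
\rho_n(\alpha,\nu_n)(\kappa(p))=\Psi_n^{\alpha\nu_n}(\alpha p)
\longrightarrow\kappa(\alpha p)=\alpha(\kappa(p)).
\]
So the M\"obius maps $\rho_n(\alpha,\nu_n)$ converge to $\alpha$ at $0$, $1$
and $\infty$, and hence in $\PSL$.
\end{proof}

The limiting action on $L\times\HH$ is the product of the action on the leaf
space and the holonomy representation of $M$. Every leaf of its quotient is a
locally isometric cover of $M$.

\begin{ex}
Integer surgeries on the figure-eight knot with coefficient at least $5$ give
non-Haken hyperbolic manifolds. They carry skew $\mathbb{R}$-covered Anosov
flows \cite{f94}, whose weak stable foliations come from slitherings
\cite{thu}. Every leaf is a plane or a cylinder. So the subgroup of $\Gamma$
preserving $\Sigma(\lambda,\mu)$ is trivial or cyclic, and there is no
sequence of quasi-Fuchsian surface groups to which the classical double limit
theorem could be applied. Theorem \ref{slither} nevertheless recovers the
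hyperbolic structure from the weldings of the stable leaves.
\end{ex}

\begin{rem}
If $\F$ has no branching but is not uniform, the circles at infinity of the
leaves are still identified with $\Su$ (\cite{c00}, \cite{f02}). However, the
flow time between two leaves can then be unbounded. We used its boundedness to
construct the welding, in Steps 1 and 2 of Proposition \ref{key}, and in Lemma
\ref{var}. Whether Theorem \ref{main} extends to these foliations remains
open.
\end{rem}

\end{document}
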